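\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{mathtools,amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\title{Strong-Diameter Network Decomposition in Logarithmic Time\\ via Simultaneous Random Shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\let\P\relax
\DeclareMathOperator{\P}{\mathbb{P}}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\ID}{ID}
\DeclareMathOperator{\Top}{top}
\DeclareMathOperator{\GeomCap}{GeomCap}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\maketitle

\begin{abstract}
Network decomposition is a standard way to turn sequential graph algorithms into distributed ones. We show that a decomposition with $O(\log n)$ colors and strong diameter $O(\log n)$ can be computed with high probability in $O(\log n)$ rounds in the CONGEST model. The previous bound was $O(\log^2 n)$ rounds, even with unbounded messages (Elkin and Neiman [PODC'16], matching the weak-diameter algorithm of Linial and Saks [SODA'91]). Furthermore, given $k\geq 2$, we compute a decomposition with $O(n^{1/k}\log n)$ colors and strong diameter $2k-2$ in $k+1$ rounds in the LOCAL model, where the algorithm of Elkin and Neiman takes $O(kn^{1/k}\log n)$ rounds. We complement this with a lower bound of $\Omega(\log n/\log\chi)$ rounds for $\chi$ colors. This determines the randomized LOCAL complexity of the problem from $\log^{1+\varepsilon}n$ colors up to a small power of $n$, and up to a factor $O(\log\log n)$ for $\Theta(\log n)$ colors. Our algorithms build on the capped geometric shifts of Forster, Gr\"osbacher, and de Vos [OPODIS'21], and grow all color classes at the same time.
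\end{abstract}

\section{Introduction}
\label{sec:intro}
Many distributed algorithms begin by splitting the network into pieces that are small enough to coordinate internally, and by scheduling these pieces so that adjacent ones never act together. Awerbuch, Goldberg, Luby, and Plotkin \cite{AGLP89} introduced network decompositions for this purpose.

\begin{definition}
Let $G=(V,E)$ be an unweighted graph. A \emph{strong $(\chi,D)$-network decomposition} of $G$ is a partition of $V$ into \emph{clusters}, each having a color from $\{1,\dots,\chi\}$, such that
\begin{itemize}
	\item for each cluster $C$, the induced subgraph $G[C]$ has diameter at most $D$;
	\item no edge joins two different clusters of the same color.
\end{itemize}
In a \emph{weak} decomposition, we only ask that any two vertices of a cluster have distance at most $D$ in $G$.
\end{definition}

A strong cluster can communicate over its own edges, whereas a weak cluster may depend on vertices of other clusters. We work in the usual synchronous models. The graph has $n$ vertices and $m$ edges, and each vertex knows $n$ and has a unique $O(\log n)$-bit $\ID$. Messages have $O(\log n)$ bits in the CONGEST model and are unbounded in the LOCAL model. `With high probability' means with probability at least $1-n^{-\gamma}$, for any constant $\gamma$ fixed in advance.

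Linial and Saks \cite{LS93} showed that every graph has a strong $(O(\log n),O(\log n))$-network decomposition, and they computed a weak one in $O(\log^2 n)$ rounds. Elkin and Neiman \cite{EN16} obtained strong diameter within the same number of rounds, using the random shifts of Miller, Peng, and Xu \cite{MPX13}. Later work concentrated on deterministic algorithms \cite{RG20,CG21,GGHIR23}, and reached $\tilde O(\log^2 n)$ rounds in the LOCAL model \cite{GG24}. To our knowledge, $O(\log^2 n)$ has remained the best randomized bound for strong diameter in both models. It arises because the $O(\log n)$ color classes are carved out one after the other, in $O(\log n)$ rounds each.

For weak diameter, this sequential structure is easy to avoid in the LOCAL model. One runs $O(\log n)$ independent clusterings of the whole graph in parallel, and each vertex keeps the first one in which it succeeds; see also the remark on an $O(\log n)$-round LOCAL algorithm in \cite{DP26}. This does not give strong diameter. A cluster that loses some vertices to other colors can be left with an arbitrarily long component, as happens when a path with an apex loses its apex.

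Our main result is that the color classes can nevertheless be grown simultaneously, even with small messages.

\begin{theorem}\label{thm:congest}
There is a CONGEST algorithm that runs in $O(\log n)$ rounds and with high probability outputs a strong $(O(\log n),O(\log n))$-network decomposition. It sends $O(m)$ messages in expectation.
\end{theorem}

The bounds on the rounds, the colors, and the diameter hold for every outcome of the random choices, and so does the separation of clusters of equal color. The only possible failure is that some vertex stays unclustered, in which case that vertex knows it.

\subparagraph*{Trading Colors for Diameter}
Smaller clusters require more colors. For a parameter $k$, Elkin and Neiman \cite{EN16} obtain strong diameter $2k-2$ with $O(n^{1/k}\log n)$ colors in $O(kn^{1/k}\log n)$ rounds, or with $O(kn^{1/k})$ colors in $O(k^2n^{1/k})$ rounds, both with constant probability. For constant $k$ these running times are polynomial in $n$. Barenboim, Elkin, and Gavoille \cite{BEG18} achieve $\tilde O(n^{1/k})$ colors in a number of rounds independent of $n$, but their diameter and running time are exponential in $k$. We obtain the first trade-off of Elkin and Neiman in time proportional to the diameter.

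\begin{theorem}\label{thm:local}
There is a LOCAL algorithm that, given $k\geq 2$, runs in $k+1$ rounds and with high probability outputs a strong $(O(n^{1/k}\log n),2k-2)$-network decomposition.
\end{theorem}

\subparagraph*{Optimality}
With $\chi$ colors, some graphs require diameter $\Omega(\log n/\log\chi)$ \cite{LS93}. This alone does not bound the running time of an algorithm that is allowed larger clusters. We show that the same bound applies to the number of rounds, by an indistinguishability argument in the style of Linial \cite{Linial92}. The proof is in Appendix~\ref{app:lower}.

\begin{theorem}\label{thm:lower}
Let $n$ be sufficiently large, $2\leq\chi\leq n^{1/1000}$, and $D\leq n^{1/1000}$. Every LOCAL algorithm that outputs a weak $(\chi,D)$-network decomposition with probability at least $1/2$ on all $n$-vertex graphs needs at least $\frac{\log n}{1000\log\chi}$ rounds.
\end{theorem}

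If $\chi\geq\log^{1+\varepsilon}n$, then $\chi/\log n\geq\chi^{\varepsilon/(1+\varepsilon)}$, so Theorem~\ref{thm:local} uses at most $\chi$ colors for some $k=O(\log n/\log\chi)$. Hence the two bounds match.

\begin{corollary}\label{cor:tight}
Fix $\varepsilon>0$ and let $\log^{1+\varepsilon}n\leq\chi\leq n^{1/1000}$. The randomized LOCAL complexity of strong $(\chi,O(\log n/\log\chi))$-network decomposition is $\Theta(\log n/\log\chi)$.
\end{corollary}

For $\Theta(\log n)$ colors, a factor $O(\log\log n)$ remains between Theorems~\ref{thm:congest} and~\ref{thm:lower}. Our results concern the construction of the decomposition. An application that processes the colors in turn still spends $O(\chi D)$ rounds on doing so.

\subsection*{Technical Overview}
In a random shift clustering \cite{MPX13}, each vertex starts a breadth-first search at a random time, and each vertex joins the search that reaches it first. Forster, Gr\"osbacher, and de Vos \cite{FGV21} showed, for spanners and low diameter decompositions, that this process can be made entirely discrete. They draw the shifts from a capped geometric distribution, which also appears in \cite{LS93}, and resolve ties by $\ID$. The clustering then occupies a fixed window of rounds, and starting a search one round earlier changes its probability by a fixed factor. We run one such clustering per color, in overlapping windows. As in \cite{EN16}, a vertex only joins a search that is clearly ahead of the other searches of its color.

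To keep the clusters connected, a vertex stops relaying all colors once it has joined a cluster. Each color therefore spreads through a graph that the other colors are deleting vertices from. A \emph{fixed} schedule of deletions would be harmless: a search that starts one round earlier can follow the same route and arrive one round earlier, which is all that the shift argument needs. The difficulty is that the deletions depend on the search itself. By starting earlier it might displace a second search, thereby clearing the way for a third one, which then cuts its route.

We design the rules so that this cannot happen. Information travels one edge per round and only through unclustered vertices, and a search keeps spreading at this speed even after it has been spoiled by a tie. Thus no consequence of a color can overtake that color. Up to its first arrival at a vertex, we may pretend that the deletions come from an execution in which the color does not exist.

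For Theorem~\ref{thm:congest}, a vertex relays only the highest color it has heard, so one $\ID$ per message suffices. Each color is delayed by one round relative to the previous one, which makes it unlikely that many colors are skipped. We show that a vertex that hears some color $\geq a$ joins a cluster of color exactly $a$ with constant probability.

For Theorem~\ref{thm:local} there is no time to stagger the colors, so all of them share one window. Here we use both ingredients of \cite{FGV21}. The cap is so low that many colors reach it, and the tie-breaking rule ensures that one extra unit of shift turns the first search into a clear winner. From an outcome that leaves a vertex unclustered we construct exponentially many outcomes that cluster it, and we show that each of them determines the original one.

\section{The Clustering Algorithm}\label{sec:clustering}
This section describes the algorithm behind Theorem~\ref{thm:congest} and proves the properties that hold for every outcome. It has one parameter $r\in\mathbb N$, which is both the number of colors and the cap on the shifts. In Section~\ref{sec:congest}, we bound the probability that a vertex stays unclustered.

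\subsection{Construction}
For $p\in(0,1)$, let $X$ be a geometric random variable with $\P[X\geq i]=(1-p)^i$ for $i=0,1,2,\dots$. Following \cite{FGV21}, we write $\GeomCap(p,r)$ for the distribution of $\min\{X,r\}$.

A \emph{token} is a pair $x=(c,a)$ of a \emph{center} $c\in V$ and a \emph{color} $a\in\{1,\dots,r\}$. For each token $x=(c,a)$, the vertex $c$ independently samples a shift $\delta_x\sim\GeomCap(1/2,r)$ and sets the \emph{start time}
\[
s_x:=a+r-\delta_x\in\{a,\dots,a+r\}.
\]
For a set $K$ of tokens, $\Top(K)$ denotes the tokens of $K$ that have the highest color occurring in $K$, with $\Top(\emptyset)=\emptyset$.

The algorithm proceeds in integer time steps. Each vertex $v$ has a set $K_t(v)$ of the tokens it has \emph{heard} by time $t$, which is empty before the first start time. We call $v$ \emph{active at time $t$} if it has not joined a cluster at any time $t'<t$. At time $t$, each active vertex $v$ does the following.
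\begin{enumerate}
\item It sets
\[
K_t(v):=K_{t-1}(v)\cup\{(v,a): s_{(v,a)}=t\}\cup\bigcup_{u:\,(u,v)\in E}K_{t-1}(u).
\]
\item If $\Top(K_{t-1}(v))=\Top(K_t(v))=\{x\}$ for a single token $x$, then $v$ \emph{joins} $x$.
\end{enumerate}
A vertex that is not active keeps its set: $K_t(v):=K_{t-1}(v)$. The vertices that join $x=(c,a)$ form a cluster of color $a$.

In words, a vertex joins as soon as its highest token is unique and has survived one round. A vertex that has heard two tokens of its highest color stays active, and waits for a higher color.

\subsection{Tree-Support and Separation}

\begin{lemma}\label{lm:tree}
Each nonempty cluster is spanned by a tree of height at most $r$, which is rooted at its center and uses only vertices of the cluster. No vertex joins after time $2r+1$.
\end{lemma}
\begin{proof}
Suppose $v$ joins $x=(c,a)$ at time $t$. Then $x\notin K_{t-2}(v)$, since otherwise $\Top(K_{t-2}(v))=\{x\}$ and $v$ would have joined at time $t-1$. So $v$ first hears $x$ at time $t-1$. If $v=c$, this means $t=s_x+1\leq 2r+1$.

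If $v\neq c$, then some neighbor $u$ has $x\in K_{t-2}(u)$. As $K_{t-2}(u)\subseteq K_{t-1}(u)\subseteq K_t(v)$, we get $\Top(K_{t-2}(u))=\Top(K_{t-1}(u))=\{x\}$. Hence $u$ has joined a token by time $t-1$. The set of a vertex does not change after it joins, so this token is $x$. We make $u$ the parent of $v$. Join times strictly decrease along parents, so we reach $c$ from $v$ within $t-s_x-1$ steps. Moreover, $v$ is active at time $t$ and its own token $(v,a)$ is not in $K_t(v)$, so $t<s_{(v,a)}\leq a+r$. Since $s_x\geq a$, both statements follow.
\end{proof}

\begin{lemma}\label{lm:separation}
No edge joins two different clusters of the same color.
\end{lemma}
\begin{proof}
Suppose adjacent vertices $u$ and $v$ join tokens $x$ and $y$ of the same color, at times $t_u\leq t_v$. As $v$ is active at time $t_u$, we have $x\in K_{t_u-1}(u)\subseteq K_{t_u}(v)\subseteq K_{t_v}(v)$. Now $\Top(K_{t_v}(v))=\{y\}$ implies $x=y$.
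\end{proof}

\subsection{Implementation and Running Time}\label{sec:implementation}
The sets $K_t(v)$ are only needed for the analysis. Define the \emph{summary} of a nonempty set $K$ with highest color $a$ to be $(a,\ID(c))$ if $\Top(K)=\{(c,a)\}$, and $(a,\bot)$ if $|\Top(K)|\geq 2$. The summary of a union is determined by the summaries of its parts, and the rule for joining only refers to summaries. So each vertex stores its summary, and sends it to its neighbors whenever it changes. This includes the parent information of Lemma~\ref{lm:tree}, because the parent of $v$ is any neighbor from which $v$ first received the summary of its token.

Messages have $O(\log n+\log r)$ bits, and by Lemma~\ref{lm:tree} we can stop after $2r+1$ rounds. A vertex whose final highest color is $a$ changes its summary at most $2a$ times.

\section{Constructing a Network Decomposition with Small Messages}\label{sec:congest}
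We now show that each vertex stays unclustered with probability $e^{-\Omega(r)}$. In Lemmas~\ref{lm:truncated}--\ref{lm:progress}, we remove the cap and let the shifts be geometric with $p=1/2$. Start times may then be negative, but the process is defined in the same way. For each integer $s$, we have
\begin{equation}\label{eq:start}
\P[s_{(c,b)}\leq s]=\min\{1,2^{s-b-r}\}.
\end{equation}

Fix a color $a$. We call a token \emph{high} if its color is at least $a$. For $u\in V$, let $A(u)$ be the first time at which $u$ hears a high token, or $\infty$ if it never does. We compare the actual execution with the \emph{truncated execution}, in which all high tokens are deleted and all other shifts are the same.

\begin{lemma}\label{lm:truncated}
If $t\leq A(u)$, then $u$ is active at time $t$ in the actual execution if and only if it is active at time $t$ in the truncated execution.
\end{lemma}
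\begin{proof}
We show by induction on $t$ that whenever $t<A(u)$, the set $K_t(u)$ is the same in both executions, and $u$ has joined by time $t$ either in both or in neither. Applying this to $t-1$ gives the lemma.

The statement is trivial before the first start time. Let $t<A(u)$. By the induction hypothesis, $K_{t-1}(u)$ is the same in both executions, and $u$ is active at time $t$ in both or in neither. In the latter case nothing changes. In the former case, the actual set $K_t(u)$ contains no high token. So no high token of $u$ starts at time $t$, and every neighbor $w$ satisfies $t-1<A(w)$. By the induction hypothesis for the neighbors, $u$ computes the same set in both executions, and makes the same decision.
\end{proof}

Now fix a vertex $v$, and condition on the shifts of all colors below $a$. This determines the truncated execution. We say that a walk $u_0,\dots,u_j$ is \emph{open at time $s$} if each $u_i$ is active at time $s+i$ in the truncated execution. Such a walk is also open at every earlier time. For $c\in V$ and an integer $t$, define the latest departure time
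\[
L_c(t):=\max\{s\in\mathbb Z:\text{some walk from $c$ to $v$ of length at most $t-s$ is open at time $s$}\}.
\]
This is finite if $c$ lies in the component of $v$, and we set it to $-\infty$ otherwise. Since we can start any open walk one step earlier, we have
\begin{equation}\label{eq:lipschitz}
L_c(t)\leq t\qquad\text{and}\qquad L_c(t+1)\leq L_c(t)+1.
\end{equation}
The numbers $L_c(t)$ do not depend on the high tokens. Still, they tell us up to one time step which high tokens reach $v$ first.

\begin{lemma}\label{lm:arrival}
Let $t$ be an integer.
\begin{enumerate}
\item If some high token $x$ with center $c$ has $s_x\leq L_c(t)$, then $A(v)\leq t$.
\item If $A(v)\leq t$, then every high token $x\in K_{A(v)+1}(v)$ with center $c$ has $s_x\leq L_c(t)+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first part, take a walk $c=u_0,\dots,u_j=v$ that is open at time $s_x$, with $s_x+j\leq t$. We show $A(u_i)\leq s_x+i$ by induction on $i$. If $A(u_i)>s_x+i$, then by Lemma~\ref{lm:truncated} the vertex $u_i$ is active at time $s_x+i$ in the actual execution. At that time it hears $x$ if $i=0$, and a high token from $u_{i-1}$ if $i>0$. This is a contradiction.

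For the second part, we trace $x$ back to its center in the actual execution. This gives a path $c=u_0,\dots,u_j=v$ such that $u_i$ first hears $x$ at time $s_x+i$, where $s_x+j\leq A(v)+1$. In particular, $u_i$ is active at all times up to $s_x+i$. Suppose that $A(u_i)<s_x+i-1$ for some $i$. Then a high token is relayed along $u_i,\dots,u_j$, and
\[
A(v)\leq A(u_i)+j-i<s_x+j-1\leq A(v),
\]
which is impossible. So $s_x+i-1\leq A(u_i)$ for all $i$, and by Lemma~\ref{lm:truncated} the path is open at time $s_x-1$. As $s_x-1+j\leq t$, we conclude that $s_x-1\leq L_c(t)$.
\end{proof}

Let $F_a$ be the event that $v$ ever hears a token of color at least $a$, and let $W_a\subseteq F_a$ be the event that $v$ joins a token of color $a$.

\begin{lemma}\label{lm:progress}
We have $\P[W_a]\geq\P[F_a]/32$.
\end{lemma}
\begin{proof}
We prove the inequality conditioned on the shifts of the colors below $a$. Define
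\[
\mu(t):=\sum_{c\in V}\P[s_{(c,a)}\leq L_c(t)].
\]
By \eqref{eq:start} and \eqref{eq:lipschitz}, we have $\mu(t+1)\leq 2\mu(t)$, and $\mu(t)\to 0$ as $t\to-\infty$. From now on, let $t$ be the largest integer with $t\leq 2r$ and $\mu(t)\leq 1/8$. Every term of $\mu(t)$ is less than $1$, so $\mu(t)=\sum_c 2^{L_c(t)-a-r}$.

Call a high token $x$ with center $c$ a \emph{contender} if $s_x\leq L_c(t)+1$. The expected number $\nu$ of contenders satisfies
\[
\nu\leq\sum_{c\in V}\sum_{b\geq a}2^{L_c(t)+1-b-r}\leq 4\mu(t)\leq\frac12.
\]
Let $E_c$ be the event that $s_{(c,a)}\leq L_c(t)$ and that no token other than $(c,a)$ is a contender. These events are disjoint. By independence of the shifts and a union bound,
\[
\sum_{c\in V}\P[E_c]\geq(1-\nu)\sum_{c\in V}\P[s_{(c,a)}\leq L_c(t)]\geq\frac{\mu(t)}{2}.
\]

Suppose that $E_c$ holds, and write $\tau=A(v)$. By Lemma~\ref{lm:arrival}, we have $\tau\leq t$, and no high token other than $(c,a)$ lies in $K_{\tau+1}(v)$. The set $K_\tau(v)$ contains a high token, and $K_{\tau-1}(v)$ does not. So $v$ is active at time $\tau$ and does not join at that time, and $\Top(K_\tau(v))=\Top(K_{\tau+1}(v))=\{(c,a)\}$. Thus $v$ joins $(c,a)$ at time $\tau+1$. This proves $\P[W_a]\geq\mu(t)/2$.

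If $t<2r$, then $\mu(t)\geq\mu(t+1)/2>1/16$, and so $\P[W_a]\geq 1/32$. It remains to consider $t=2r$. The token $(v,a)$ starts by time $2r$, so by then $v$ has either heard a high token or joined a cluster. Hence $F_a$ implies $A(v)\leq t$, and by Lemma~\ref{lm:arrival} there is a contender. Therefore $\P[F_a]\leq\nu\leq4\mu(t)\leq 8\P[W_a]$.
\end{proof}

We combine this with the results of Section~\ref{sec:clustering}.

\begingroup
\def\thetheorem{\ref{thm:congest}}
\begin{theorem}[Restated]
There is a CONGEST algorithm that runs in $O(\log n)$ rounds and with high probability outputs a strong $(O(\log n),O(\log n))$-network decomposition. It sends $O(m)$ messages in expectation.
\end{theorem}
\addtocounter{theorem}{-1}
\endgroup
\begin{proof}
We run the algorithm with $r=\lceil 32(\gamma+2)\ln n\rceil$. By Section~\ref{sec:clustering}, it takes at most $2r+1$ rounds, and it outputs a strong $(r,2r)$-network decomposition provided that every vertex joins a cluster.

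First consider uncapped shifts. A vertex that joins a token of color $a$ never hears a higher color, so $F_{a+1}\subseteq F_a\setminus W_a$. Lemma~\ref{lm:progress} gives $\P[F_a]\leq(31/32)^{a-1}$. A vertex that never joins hears its own token of color $r$, so it stays unclustered with probability at most $\P[F_r\setminus W_r]\leq(31/32)^r$. Its expected highest color is $\sum_a\P[F_a]\leq 32$.

Capping the $nr$ shifts changes at least one of them with probability at most $nr2^{-r-1}$. So the actual algorithm fails with probability at most
\[
n(31/32)^r+nr2^{-r-1}\leq 2ne^{-r/32}\leq n^{-\gamma}.
\]
The expected number of messages that a vertex sends to each neighbor is at most $64+2r\cdot nr2^{-r-1}=O(1)$.
\end{proof}

\section{Constructing a Network Decomposition in $k+1$ Rounds}\label{sec:local}
The algorithm above spends one round per color. To prove Theorem~\ref{thm:local}, we let all colors run in the same window, and vertices relay all of them. Given $k\geq2$, we set
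\[
q:=(2n)^{-1/k}\qquad\text{and}\qquad\chi:=\lceil 8(\gamma+1)q^{-1}\ln n\rceil=O(n^{1/k}\log n).
\]

\subsection{Construction}
The tokens are now the pairs $x=(c,a)\in V\times\{1,\dots,\chi\}$. Two different tokens of the same color are \emph{rivals}. Each token independently gets a shift $\delta_x\sim\GeomCap(1-q,k)$. As in \cite{FGV21}, we break ties by $\ID$. For this purpose, we fix numbers $\varepsilon_x\in(0,1)$ that strictly increase with the lexicographic order of $(\ID(c),a)$, and set
\[
s_x:=k-\delta_x+\varepsilon_x.
\]
Each token $x$ has two \emph{signals}: a \emph{probe}, which arrives at its center at time $s_x-1$, and a \emph{claim}, which arrives there at time $s_x$. As before, a vertex is active at time $t$ if it has not joined a cluster strictly before time $t$. The rules are as follows.
\begin{enumerate}
\item If a signal first arrives at $v$ at time $t$ and $v$ is active at time $t$, then $v$ \emph{receives} it, and the signal arrives at all neighbors of $v$ at time $t+1$. All other arrivals are ignored.
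\item If $v$ receives the claim of $x$ and has not received the probe of any rival of $x$, then $v$ joins $x$.
\end{enumerate}
Signals of different tokens never arrive at the same time, so the process is well defined.

We call a walk $u_0,\dots,u_j$ \emph{open at time $s$} in a given execution if each $u_i$ is active at time $s+i$. We say that it \emph{ends at time} $s+j$. A vertex $v$ has received a signal by time $t$ if and only if some walk from the center to $v$ is open at the start time of the signal and ends by time $t$. An open walk is open at all earlier times. In particular, a vertex that receives a claim at time $t$ has received the corresponding probe by time $t-1$.

\begin{lemma}\label{lm:localstructure}
Each cluster has strong diameter at most $2k-2$, and no edge joins two different clusters of the same color. The clusters can be computed in $k+1$ rounds in the LOCAL model.
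\end{lemma}
\begin{proof}
Suppose that $v$ joins $x=(c,a)$, and let $c=u_0,\dots,u_j=v$ be a path such that $u_i$ receives the claim of $x$ at time $s_x+i$. If some $u_i$ had received a rival probe before that time, this probe would have followed the rest of the path and reached $v$ before the claim. So all $u_i$ join $x$. If $v\neq c$, then $v$ joins before the probe of its own token $(v,a)$ starts, which gives $s_x+j<s_{(v,a)}-1<k$. As $s_x>0$, we get $j\leq k-1$.

Next, suppose that adjacent vertices $u$ and $v$ join rivals $x$ and $y$ at times $t_u<t_v$. Then $u$ has received the probe of $x$ by time $t_u-1$, and $v$ has received it by time $t_u$. So $v$ cannot join $y$, a contradiction.

Finally, all signals start after time $-1$, and all vertices that join do so before time $k+1$. For each $i=0,\dots,k$, one round delivers all signals that arrive over edges in the interval $(i,i+1)$. Each vertex processes them, together with its own signals for this interval, in the order of the $\varepsilon_x$.
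\end{proof}

\subsection{The Probability of Staying Unclustered}
We first prove an analogue of Lemma~\ref{lm:truncated}. Let $S$ be a set of colors, and consider two executions whose shifts agree on all colors outside $S$. Let $A(u)$ be the first time at which $u$ receives a claim with a color in $S$ in at least one of the two executions, or $\infty$ if there is no such time.

\begin{lemma}\label{lm:coupling}
Let $u_0,\dots,u_j$ be a walk and let $s+j\leq A(u_j)$. If the walk is open at time $s$ in one of the two executions, then it is open at time $s$ in the other.
\end{lemma}
\begin{proof}
We first show that at all times $t<A(u)$, a vertex $u$ receives the same signals of colors outside $S$ in both executions, and joins in both or in neither. We use induction over the finitely many times at which signals arrive. By the induction hypothesis, $u$ is active at time $t$ in both executions or in neither, and we may assume the former. Every neighbor $w$ has $A(w)>t-1$, since otherwise $u$ would receive a claim with a color in $S$ by time $t$. So the same signals of colors outside $S$ arrive at $u$ at time $t$. As $t<A(u)$, the vertex $u$ can only join a color outside $S$ at this time, and this decision only depends on the signals of that color. This completes the induction. Consequently, for $t\leq A(u)$, the vertex $u$ is active at time $t$ in both executions or in neither.

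It now suffices to show $s+i\leq A(u_i)$ for all $i$, which we do for $i=j,j-1,\dots,0$. The case $i=j$ is our assumption. If the inequality holds for all larger indices, then $u_{i+1},\dots,u_j$ is open at time $s+i+1$ in both executions. If we had $A(u_i)<s+i$, then the claim that $u_i$ receives at time $A(u_i)$ would follow this walk. It would be received by $u_j$ before time $s+j\leq A(u_j)$, which is impossible.
\end{proof}

Fix a vertex $v$, and let $B$ be the set of shift vectors $\delta$ for which $v$ stays unclustered. For $\delta\in B$ and a color $a$, let $x_a$ be the token of color $a$ whose probe $v$ receives first, and let $t_a$ be the time at which this happens. This token exists, because $v$ receives its own probe. For any $\delta$, let $U(\delta)$ be the set of colors in which no shift equals the cap $k$. For $\delta\in B$ and $S\subseteq U(\delta)$, we obtain $\delta^S$ from $\delta$ by increasing the shift of $x_a$ by one for each $a\in S$.

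\begin{lemma}\label{lm:raise}
If $S\neq\emptyset$, then under $\delta^S$ the vertex $v$ joins $x_b$ for some $b\in S$.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lm:coupling} to the executions under $\delta$ and $\delta^S$, and write $\tau=A(v)$.

We first show that $\tau\leq t_a$ for each $a\in S$. Suppose $t_a<\tau$. Then the walk that takes the probe of $x_a$ to $v$ under $\delta$ is also open under $\delta^S$. Under $\delta^S$, the claim of $x_a$ starts exactly when its probe starts under $\delta$. So $v$ receives this claim by time $t_a<\tau$, a contradiction.

Thus $\tau$ is finite. In one of the two executions, $v$ receives at time $\tau$ the claim of a token $y$ with a color $b\in S$, and it has received the probe of $y$ earlier. Under $\delta$, the vertex $v$ receives no probe of color $b$ before time $t_b\geq\tau$. So this execution is the one under $\delta^S$.

Let $z$ be a rival of $x_b$. Its shift is the same in both executions. If $v$ received the probe of $z$ before time $\tau$ under $\delta^S$, then by Lemma~\ref{lm:coupling} it would also do so under $\delta$, which we have just excluded. Hence $y=x_b$, and $v$ joins $x_b$ at time $\tau$.
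\end{proof}

\begin{lemma}\label{lm:localprob}
The vertex $v$ stays unclustered with probability at most $e^{-q\chi/8}$.
\end{lemma}
\begin{proof}
The map $(\delta,S)\mapsto\delta^S$, defined for $\delta\in B$ and $S\subseteq U(\delta)$, is injective. Indeed, we can recover $(\delta,S)$ from $\delta^S$ by repeating the following step until $v$ stays unclustered: run the algorithm, and decrease the shift of the token that $v$ joins by one. By Lemma~\ref{lm:raise}, each step turns a vector $\delta^{S'}$ with $S'\neq\emptyset$ into $\delta^{S'\setminus\{b\}}$ for some $b\in S'$. So the procedure stops exactly at $\delta$, and $S$ is the set of colors it has changed.

Increasing a shift from $i$ to $i+1$ multiplies its probability by $q$ if $i+1<k$, and by $q/(1-q)$ if $i+1=k$. Thus $\P[\delta^S]\geq q^{|S|}\P[\delta]$, and injectivity gives
\[
1\geq\sum_{\delta\in B}\sum_{S\subseteq U(\delta)}\P[\delta^S]\geq\sum_{\delta\in B}\P[\delta](1+q)^{|U(\delta)|}=\E\left[\mathbf 1_B\cdot(1+q)^{|U|}\right].
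\]
Each shift equals the cap with probability $q^k=1/(2n)$. So the colors lie in $U$ independently, each with probability at least $1/2$, and
\[
\E\left[(1+q)^{-|U|}\right]\leq\left(\frac12+\frac1{2(1+q)}\right)^{\chi}\leq\left(1-\frac q4\right)^{\chi}\leq e^{-q\chi/4}.
\]
By the Cauchy--Schwarz inequality, $\P[B]^2$ is at most the product of these two expectations.
\end{proof}

By the choice of $\chi$ and a union bound, all vertices are clustered with probability at least $1-n^{-\gamma}$. With Lemma~\ref{lm:localstructure}, this proves our second result.

\begingroup
\def\thetheorem{\ref{thm:local}}
\begin{theorem}[Restated]
There is a LOCAL algorithm that, given $k\geq 2$, runs in $k+1$ rounds and with high probability outputs a strong $(O(n^{1/k}\log n),2k-2)$-network decomposition.
\end{theorem}
\addtocounter{theorem}{-1}
\endgroup

\section{Conclusion}
We have shown that an entire strong network decomposition can be computed in asymptotically the same number of rounds as a single random shift clustering. This lowers the running time for the standard parameters from $O(\log^2 n)$ to $O(\log n)$ in the CONGEST model, and it gives tight bounds in the LOCAL model once $\log^{1+\varepsilon}n$ colors are allowed.

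We do not know whether $\Theta(\log n)$ colors require $\Omega(\log n)$ rounds, or whether the running time of Theorem~\ref{thm:local} is achievable with small messages for all $k$. It would also be interesting to see whether overlapping the colors can speed up the deterministic algorithm of Ghaffari and Grunau \cite{GG24}.

\appendix

\section{A Lower Bound on the Number of Rounds}\label{app:lower}
We prove Theorem~\ref{thm:lower}. The hard graph is a long cycle of layers that locally looks like a regular tree. A fast algorithm cannot tell the layers apart, so some color is frequent in all of them, and this forces a long monochromatic path.

Consider an algorithm with $T<\frac{\log n}{1000\log\chi}$ rounds. We set
\[
N:=\lfloor n^{1/4}\rfloor,\qquad \ell:=2D+4,\qquad \alpha:=\frac1{4\chi},\qquad d:=\frac{3}{\alpha^2}=48\chi^2,\qquad M:=(2d)^{2T+4}.
\]
We have $2d\leq\chi^9$ and $\frac{\log n}{1000\log\chi}\geq1$. Therefore $2T+4\leq\frac{6\log n}{1000\log\chi}$ and $M\leq n^{0.054}$.

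\subparagraph*{The Graph}
Take layers $V_i$ of $N$ vertices each, for $i\in\mathbb Z/\ell\mathbb Z$. Join each pair of consecutive layers by $d$ independent, uniformly random perfect matchings. We call a vertex \emph{tree-like} if the edges incident to the vertices within distance $T+1$ of it contain no cycle, where parallel edges count as a cycle. With probability $1-o(1)$, the following two properties hold.
\begin{enumerate}
\item For all $i$ and all $X\subseteq V_i$, $Y\subseteq V_{i+1}$ of size at least $\alpha N$, there is an edge between $X$ and $Y$.
\item Each layer contains at least $3N/4$ tree-like vertices.
\end{enumerate}
For the first property, one matching avoids $X\times Y$ with probability at most $(1-\alpha)^{\alpha N}\leq e^{-\alpha^2N}$. So the property fails with probability at most $\ell\,4^Ne^{-3N}$. For the second, expose the relevant edges around a vertex in breadth-first order. There are fewer than $M$ of them, and each leads to an already visited vertex with probability at most $M/(N-M)$. By Markov's inequality, the property fails with probability at most $4\ell M^2/(N-M)=o(1)$.

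We fix a graph with both properties, merge parallel edges, and add isolated vertices until there are $n$ vertices.

\subparagraph*{A Color That Is Frequent in Every Layer}
Give each vertex in the layers an independent, uniformly random $\ID$ from $\{1,\dots,n\}$ and a random port numbering. As $(\ell N)^2=o(n)$, these $\ID$s are distinct with probability $1-o(1)$, and in that case the isolated vertices get the remaining $\ID$s. Whenever the algorithm does not output a color at a vertex, for instance because it sees a repeated $\ID$, we let it output color $1$.

The colors of all tree-like vertices have the same distribution. Let $a$ be a color that has probability at least $1/\chi$ under this distribution, and let $X_i$ be the set of tree-like vertices in $V_i$ that output $a$. Then $\E[|X_i|]\geq3\alpha N$. The outputs of vertices at distance more than $2T+2$ are independent, so the variance of $|X_i|$ is at most $NM$. By Chebyshev's inequality, we have $|X_i|\geq2\alpha N$ for all $i$, except with probability at most
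\[
\ell\cdot\frac{NM}{(\alpha N)^2}=\frac{16\,\ell\chi^2M}{N}=o(1).
\]

\subparagraph*{A Long Monochromatic Path}
Suppose $|X_i|\geq2\alpha N$ for all $i$. Let $R_0:=X_0$, and let $R_{i+1}$ consist of the vertices of $X_{i+1}$ that have a neighbor in $R_i$. If $|R_i|\geq\alpha N$, then the first property gives $|X_{i+1}\setminus R_{i+1}|<\alpha N$, and so $|R_{i+1}|\geq\alpha N$. Hence $R_{D+1}$ is nonempty, and there is a path of color $a$ from $V_0$ to $V_{D+1}$. In a network decomposition, this path would lie within a single cluster. However, its endpoints have distance at least $D+1$ in the graph.

Thus the algorithm fails with probability $1-o(1)$, also when we condition on the $\ID$s being distinct. So it fails with probability greater than $1/2$ for some fixed assignment of $\ID$s and ports, which proves Theorem~\ref{thm:lower}. \qed

\end{document}
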